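\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathscr A}
\newcommand{\sH}{\mathscr H}
\newcommand{\bc}{\mathbf c}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\eps}{\varepsilon}
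\newcommand{\dd}{\,\mathrm d}
\newcommand{\comp}{\mathrm{comp}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title[Decay of correlations on covers of polynomial growth]{Decay of correlations for isometric extensions of Anosov flows on covers of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We expand to all orders the correlations of isometric extensions of Anosov flows on Galois covers whose group has polynomial growth of degree $D$. For every equilibrium state without drift, the leading order is $t^{-D/2}$. The expansion is uniform over the cover, and our hypotheses are necessary for this uniform statement. On all other Galois covers, correlations decay faster than any power of time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Decay of correlations for Anosov flows on Galois covers}

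Let $(\varphi_t)_{t\in\R}$ be a smooth transitive Anosov flow on a closed connected manifold $M_0$, with generator $X$. Its Anosov $1$-form $\alpha$ is given by $\alpha(X)=1$ and $\ker\alpha=E_s\oplus E_u$. Let $\mu_0$ be the equilibrium state of a H\"older potential $V$, for instance an invariant volume. Consider a connected Galois cover $M\to M_0$, with group $\Gamma$ acting on the right. We keep the notation $\varphi_t$ for the lifted flow, and write $\mu_M$ for the lifted measure.

Two invariants govern the correlations on $M$. The first is the growth of the balls $B_R$ for a word length $|\cdot|$ on $\Gamma$. By \cite{Gr,DW}, either $|B_R|/R^A\to\infty$ for every $A$, or $\Gamma$ is virtually nilpotent. In the second case $|B_R|\asymp R^D$ for an integer $D$, and $\Gamma$ has \emph{polynomial growth of degree $D$}.

The second is the drift. For $\xi\in\Hom(\Gamma,\R)$, let $\eta_\xi$ be a closed $1$-form on $M_0$ whose lift has integral $\xi(\gamma)$ from $z$ to $z\gamma$. With $\Pr$ the pressure, set
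\[
\beta(\xi):=\Pr(V+\eta_\xi(X))-\Pr(V).
\]
This function is convex and analytic. The \emph{drift} is $\beta'(0)\colon\xi\mapsto\int\eta_\xi(X)\dd\mu_0$.

Fix a relatively compact open set $U$ whose translates cover $M$, and put
\[
\|f\|_k:=\sum_{\gamma\in\Gamma}(1+|\gamma|)^k\|f(\cdot\,\gamma)\|_{C^k(U)}.
\]
Continuity of bilinear forms will refer to this family of norms.

\begin{theorem}[Decay of correlations on Galois covers]\label{t1}
Let $f,g\in C^\infty_{\comp}(M)$.
\begin{enumerate}
\item[(i)] Suppose that $\Gamma$ has polynomial growth of degree $D$, that the drift vanishes, and that $d\alpha\ne0$. There are a constant $\kappa>0$ and continuous bilinear forms $C_j$ such that, for each $N\geq1$, some $k=k(N)$ and all $t\geq1$,
\begin{equation}\label{e:main}
\begin{split}
t^{D/2}\int_M f\circ\varphi_{-t}\cdot g\dd\mu_M={}&\kappa\int_Mf\dd\mu_M\int_Mg\dd\mu_M\\
&+\sum_{j=1}^{N-1}t^{-j}C_j(f,g)+O(t^{-N}\|f\|_k\|g\|_k).
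\end{split}
\end{equation}
\item[(ii)] If $\Gamma$ does not have polynomial growth, or if the drift is non-zero, then $\int_M f\circ\varphi_{-t}\cdot g\dd\mu_M=O(t^{-N})$ for every $N$.
\end{enumerate}
\end{theorem}

The starting point of this article is \cite[Theorems 1.1 and 1.2]{CLM}, by Ceki\'c, Lefeuvre and Mu\~noz-Thon, which concern $\Gamma=\Z^d$ and an invariant volume. For $\Gamma=\Z^d$ we have $D=d$ and $\kappa=(2\pi)^{-d/2}(\det\beta''(0))^{-1/2}$. For the integer Heisenberg group, $D=4$ and the rate is $t^{-2}$.

\begin{remark}
The vanishing of the drift is not assumed in \cite{CLM}, but it is needed there as well. Suspend a hyperbolic automorphism of $\mathbb T^2$ with a smooth roof which is not cohomologous to a constant. This flow preserves a volume and has $d\alpha\neq0$. Yet on the $\Z$-cover $\mathbb T^2\times\R$, correlations of compactly supported functions vanish for large $t$. The first derivative of the leading resonance in \cite[Lemma 4.4]{CLM} is $-i$ times the drift. Being purely imaginary, it is not controlled by the maximum argument used there.
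\end{remark}

\subsection{Decay of correlations for isometric extensions}

Let $G$ be a compact connected Lie group, $P_0\to M_0$ a principal $G$-bundle, and $(\psi_t)$ a smooth $G$-equivariant lift of the flow to $P_0$. The pullback $P\to M$ of $P_0$ is a principal $(G\times\Gamma)$-bundle over $M_0$. It carries the lifted flow, still denoted $(\psi_t)$, and the measure $\nu$ which is locally the product of $\mu_M$ and the Haar probability measure. The norms $\|\cdot\|_k$ on $P$ are defined as above. We study
\[
\cC_{f,g}(t,\gamma):=\int_Pf(\psi_{-t}w)\,g(w\gamma^{-1})\dd\nu(w),\qquad \cC_{f,g}(t):=\cC_{f,g}(t,e).
\]

A \emph{leg} is a path of length at most one in a strong stable leaf, a strong unstable leaf, or an orbit. Legs lift to the corresponding leaves of $(\psi_t)$; this is the parallel transport of the dynamical connection. A loop $\ell$ made of legs therefore has a holonomy
\[
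\hol(\ell)\in\GG:=\R\times G\times\Gamma,
\]
defined up to conjugation, where we take $-\int_\ell\alpha$ as first component. For loops in $M$ the last component is trivial. The \emph{transitivity group} $H\leq G$ is the closure of the group of $G$-components of holonomies of loops in $M_0$ at a base point.

For a unitary character $\chi$ of $\R\times G$, let $|\chi|$ be the norm of its differential. We use the following Diophantine condition.
\begin{enumerate}
\item[\textbf{(D)}] There are $k,\vartheta,c>0$ such that, whenever $|\chi|\geq1$, some loop $\ell$ in $M$ with at most $k$ legs satisfies $|\chi(\hol\ell)-1|\geq c|\chi|^{-\vartheta}$.
\end{enumerate}
Let $F_1,\dots,F_a$ be the central components of the curvature of the dynamical connection. The hypotheses of \cite[Theorem 1.2]{CLM} are that $H=G$ and that $(d\alpha,F_1,\dots,F_a)$ are linearly independent. This independence implies (D) on every cover, see Lemma~\ref{l:curv}.

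\begin{theorem}\label{t2}
Both parts of Theorem~\ref{t1} hold for $(P,\psi_t,\nu)$, when the assumption $d\alpha\neq0$ in (i) is replaced by $H=G$ and \textup{(D)}. The forms $C_j(f,g)$ depend only on the averages of $f$ and $g$ over the $G$-fibers.
\end{theorem}

The expansion is uniform in $\gamma$, and in that form it characterizes our hypotheses. To state this, we may assume that $\Gamma$ is torsion-free nilpotent (\S\ref{s:red}). It is then a lattice in a simply connected nilpotent Lie group, which we identify with its Lie algebra $\fn$. Lebesgue measure is normalized so that $\Gamma$ has covolume one. Write the lower central series as $\fn_j=\fv_j\oplus\fn_{j+1}$, with $\fn_1=\fn$. For $R\in\R\setminus\{0\}$, let $\delta_R$ be multiplication by $R^j$ on $\fv_j$. The Bass--Guivarc'h formula reads $D=\sum j\dim\fv_j$.

\begin{theorem}[Uniform expansion]\label{t3}
Let $\Gamma$ be torsion-free nilpotent, and suppose that the drift vanishes. If $H=G$ and \textup{(D)} holds, there are a probability density $p$ in the Schwartz space $\mathcal S(\fn)$, with $p(0)>0$, and functions $\phi_j\in\mathcal S(\fn)$, bilinear and continuous in $(f,g)$, such that
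\[
\phi_0=p\int_Pf\dd\nu\int_Pg\dd\nu,\qquad\phi_j\circ\delta_{-1}=(-1)^j\phi_j,
\]
and such that, for each $N\geq1$, some $k$ and all $t\geq1$,
\begin{equation}\label{e:unif}
\sup_{\gamma\in\Gamma}\Big|\cC_{f,g}(t,\gamma)-\sum_{j=0}^{N-1}t^{-\frac{D+j}2}\phi_j(\delta_{1/\sqrt t}\gamma)\Big|\leq C_Nt^{-\frac{D+N}2}\|f\|_k\|g\|_k.
\end{equation}
Conversely, if \eqref{e:unif} holds with $N=1$ for some probability density $p\in\mathcal S(\fn)$ and all $f,g\in C^\infty_{\comp}(P)$, then $H=G$ and \textup{(D)} holds.
\end{theorem}

The density $p$ is a hypoelliptic heat kernel on the graded group associated with $\fn$, see \eqref{e:D}. Unlike \cite{CLM}, we do not compute the order $k$ of the norms.

\subsection{Non-zero drift}

A drift contributes an exponential factor, but does not alter the power of $t$.

\begin{theorem}\label{t4}
Suppose that $\Gamma$ has polynomial growth of degree $D$, that $H=G$, and that \textup{(D)} holds. If $\beta$ has a critical point $\xi$, there are Radon measures $\nu_\pm$ of full support on $P$ and bilinear forms $C_j$ such that, for all $f,g\in C^\infty_{\comp}(P)$ and $N\geq1$,
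\[
\cC_{f,g}(t)=e^{\beta(\xi)t}\,t^{-D/2}\Big(\nu_-(f)\nu_+(g)+\sum_{j=1}^{N-1}t^{-j}C_j(f,g)+O(t^{-N})\Big).
\]
If $\beta$ has no critical point, there are non-empty open sets $U_1,U_2\subset M$ with $\varphi_t(U_1)\cap U_2=\emptyset$ for all $t\geq0$, so no such expansion exists.
\end{theorem}

In particular, the first case occurs whenever the flow on $M$ has a dense forward orbit.

\subsection{Application to frame flows}

\begin{corollary}
Let $Z_0$ be a closed connected oriented manifold of negative curvature whose frame flow is ergodic, and let $Z\to Z_0$ be a connected Galois cover with group $\Gamma$. Take for $\mu_0$ the Liouville or the Bowen--Margulis measure. If $\Gamma$ has polynomial growth of degree $D$, the frame flow of $Z$ satisfies \eqref{e:main}. Otherwise its correlations decay faster than any power of $t$.
\end{corollary}

Indeed, ergodicity gives $H=G$, and the drift vanishes because $\mu_0$ is invariant under $v\mapsto-v$. The form $d\alpha$ is exact and non-zero. The number $a$ is zero unless $\dim Z_0=3$. In that case $a=1$, and $F_1$ is not exact, since it represents a non-zero multiple of the Euler class on each unit sphere. Thus Theorem~\ref{t2} applies.

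\subsection{Related results}

For $\Z^d$-covers, complete expansions go back to Dolgopyat, N\'andori and P\`ene \cite{DNP}, who treat geodesic flows and Lorentz gases. The leading term for homogeneous frame flows is due to Oh and Pan \cite{OP}. Further expansions for Abelian extensions appear in \cite{CLM,BLW,KOP}. Beyond Abelian groups, Gomez and Terhesiu \cite{GT} prove a local limit theorem for extensions of Gibbs--Markov maps by $\Z/2\Z\ltimes\Z^d$. Exponential rates for general group extensions are studied in \cite{St,DS}.

For independent steps on nilpotent groups, local limit theorems are proved in \cite{Al,Ho,BB}. Katsuda \cite{Ka} gives expansions for heat kernels on nilpotent covers, and for the counting of closed geodesics of hyperbolic surfaces. He leaves open Anosov flows and transfer operators with nilpotent twists. To our knowledge, even the leading term of \eqref{e:main} is new when $\Gamma$ is not virtually Abelian.

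Floquet theory is not available for such groups. Instead, we use a Grushin problem (see \cite{SZ}) to reduce the transfer operator to a single convolution operator on $\Gamma$. We build a parametrix for it from the heat kernel, in the spirit of the homogenization arguments of \cite{Al}. The error of this parametrix is not small. The main point, Proposition~\ref{p:inv}, is that it becomes small after multiplication by a high power of a contraction supplied by the Grushin problem.

The other ingredients are adapted from earlier work. The high-frequency estimate follows Dolgopyat's method of approximate eigenfunctions \cite{Do98,Do02}; see \cite{CL,PZ} for compact extensions of flows. Homoclinic orbits are used as in \cite{Pa}, and the drift is removed by a change of potential as in \cite{Sh}. For groups of larger growth we use a Nash argument, as for random walks \cite{VSC}.

\subsection{Organization of the article}

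The geometry and the symbolic model are set up in \S\ref{s:geom}. In \S\ref{s:transfer} we express correlations through transfer operators and study their quasimodes. Low frequencies are analyzed in \S\ref{s:low}. The high-frequency estimate and the proofs of the theorems occupy \S\ref{s:proofs}. The letters $c,C$ denote positive constants which may change from line to line.

\section{Galois covers and isometric extensions}\label{s:geom}

\subsection{Reduction to nilpotent covers}\label{s:red}

A group $\Gamma$ of polynomial growth has a torsion-free nilpotent normal subgroup $\Gamma'$ of finite index. Replace $M_0$ by $M/\Gamma'$. This changes neither $P$, $D$ nor (D), and it multiplies $\nu$ by a constant. The flow remains transitive, pressures are unchanged, and equilibrium states lift to equilibrium states. The new transitivity group has finite index in $H$. Since $G$ is connected, the condition $H=G$ is preserved.

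A critical point of $\beta$ also remains critical. Indeed, let $\eta$ be a closed form on $M/\Gamma'$ which is exact on $M$. The derivative of the pressure in this direction is the integral of $\eta(X)$ against a $\Gamma/\Gamma'$-invariant measure. So we may average $\eta$ over $\Gamma/\Gamma'$. The average descends to $M_0$, where it is cohomologous to some $\eta_\zeta$ with $\zeta\in\Hom(\Gamma,\R)$.

\subsection{Dynamical connection}\label{s:conn}

We give $\GG$ a bi-invariant distance, Riemannian on $\R\times G$ and $\{0,1\}$-valued on $\Gamma$. The space $\widehat P=\R\times P$ is a principal $\GG$-bundle over $M_0$, with flow $\widehat\psi_t(\tau,w)=(\tau-t,\psi_tw)$, and $\hol$ is the holonomy of its dynamical connection. This connection is continuous. Its stable and unstable transports commute with the flow, and depend locally in a H\"older way on the endpoints; see \cite[\S4.2]{CL}.

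Two nearby points of $M_0$ are joined by a \emph{bracket path}: a short stable leg, then an orbit leg, then an unstable leg. Transport along it is H\"older in the pair of endpoints. Every loop is homotopic to a chain of bracket paths. Since $M$ is connected, every element of $\Gamma$ is therefore the last component of a holonomy.

\begin{lemma}\label{l:curv}
If $(d\alpha,F_1,\dots,F_a)$ are linearly independent, then \textup{(D)} holds.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the Lie algebra of $\R\times G/[G,G]$. Locally, the Abelian part of the connection is a continuous $\mathfrak a$-valued $1$-form $\mathsf A$, and $d\mathsf A=(d\alpha,F_1,\dots,F_a)$ up to signs. For $z_u\in W^u_{\rm loc}(z)$ and $z_s\in W^s_{\rm loc}(z)$, consider the loop which goes from $z$ to $z_u$, then to $z_s$ by the bracket path, then back to $z$. It has five legs and lifts to a loop in $M$. We claim that the integrals of $\mathsf A$ over these loops span $\mathfrak a$.

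Suppose that a linear form $L$ annihilates them all. Define $\Psi$ near $z$ by integrating $L\circ\mathsf A$ along an unstable leg from $z$, followed by a path in a weak stable leaf. The connection is flat on weak stable and weak unstable leaves. Hence $\Psi$ is well defined and, by assumption, it is also obtained from a stable leg followed by a path in a weak unstable leaf. So $\Psi$ has the continuous derivative $L\circ\mathsf A$ along both weak foliations. By the local product structure, $\Psi$ is $C^1$ and $d\Psi=L\circ\mathsf A$. Thus $L\circ d\mathsf A=0$, which forces $L=0$.

Choose finitely many such loops whose integrals span $\mathfrak a$. If $|\chi|\geq1$, one of them satisfies $|d\chi(\int_\ell\mathsf A)|\geq c$, where $0<c<\pi$ is fixed. As $z_u$ moves to $z$, this quantity tends continuously to $0$. It therefore equals $c$ for some loop, and then $|\chi(\hol\ell)-1|=|e^{ic}-1|$.
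\end{proof}

\subsection{Symbolic model}

By \cite{Bo,BR}, the flow on $M_0$ is a H\"older factor of the suspension of a mixing two-sided subshift of finite type $(\Sigma,\sigma)$, with a H\"older roof $r>0$. The measure $\mu_0$ is the image of $\bar r^{-1}\mu\otimes d\tau$, where $\mu$ is a Gibbs measure and $\bar r=\int r\dd\mu$. The periodic orbits which meet the boundaries of the Markov rectangles are not dense. We can thus fix a periodic orbit $O$, each point of which has a single preimage in the suspension.

Lift the coding map $\Sigma\to M_0$ to a H\"older map $w\colon\Sigma\to P$, and put $\widehat w=(0,w)$. Then
\[
\widehat\psi_{r(x)}\widehat w(x)=\widehat w(\sigma x)\bc(x),\qquad\bc=(-r,c^G,\omega)\colon\Sigma\to\GG.
\]
After recoding, $\omega(x)$ depends only on $x_0$. By Sinai's lemma, which also holds for compact groups \cite{PP,Do02}, we may move $w(x)$ along the flow and the $G$-fiber so that $\bc$ depends only on $(x_i)_{i\geq0}$. Replacing $r$ by a cohomologous Birkhoff average keeps it positive. We write $\bc_n=(\bc\circ\sigma^{n-1})\cdots\bc=(-r_n,c_n^G,\omega_n)$.

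The map $\Theta\colon\Sigma\times\R\times(G\times\Gamma)\to P$, $\Theta(x,\tau,h)=\psi_\tau(w(x))h$, is invariant under the transformation $T(x,h)=(\sigma x,\bc(x)h)$ of $\Sigma\times\GG$. Choose a non-negative function of $(x,\tau)$, H\"older in $x$, smooth and compactly supported in $\tau$, whose $T$-translates sum to one. Let $\ff$ and $\bg$ be its products with $f\circ\Theta$ and $g\circ\Theta$. Unfolding gives
\begin{equation}\label{e:unfold}
\cC_{f,g}(t,\gamma)=\frac1{\bar r}\sum_{n\in\Z}\int_\Sigma\int_\GG\ff(x,h)\,\bg\big(\sigma^nx,\bc_n(x)\,h\,(t,1,\gamma^{-1})\big)\dd h\dd\mu(x).
\end{equation}
For $t\geq0$, only the terms with $ct-C\leq n\leq Ct+C$ contribute. All derivatives of $\ff,\bg$ along $\R\times G$ are H\"older in $x$, with a fixed exponent.

\section{Preliminaries on transfer operators}\label{s:transfer}

In this section $\Gamma$ is arbitrary, and nothing is assumed about $H$ or (D).

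\subsection{Definitions}

Let $\Sigma^+$ be the one-sided shift, with distance $d_\theta(x,y)=\theta^{\min\{i\,:\,x_i\neq y_i\}}$. We take $\theta<1$ so close to $1$ that the H\"older data above are Lipschitz. For a Hilbert space $\cH$, let $\cB(\cH)$ be the space of Lipschitz maps $\Sigma^+\to\cH$, with norm $\|u\|_\theta=\|u\|_\infty+|u|_\theta$. We use the standard facts on scalar transfer operators from \cite{PP}.

Let $J_0>0$ be the normalized weight of the transfer operator of $\mu$. Fix $\xi\in\Hom(\Gamma,\R)$; for zero drift, only $\xi=0$ is needed. Let $e_\xi(\tau,\cdot,\gamma)=e^{\beta(\xi)\tau+\xi(\gamma)}$, a positive character of $\GG$. The potential $\log J_0+\xi(\omega)-\beta(\xi)r$ has zero pressure. So there is a Lipschitz function $\mathsf h>0$ for which
\[
J:=J_0\,e_\xi(\bc)\,\mathsf h/\mathsf h\circ\sigma\quad\text{satisfies}\quad\sum_{\sigma y=x}J(y)=1.
\]
Let $\tilde\mu$ be the Gibbs measure of $J$, $\tilde r=\int r\dd\tilde\mu$, and $J_n=\prod_{i<n}J\circ\sigma^i$. When $\xi=0$, we take $\mathsf h=1$ and $\tilde\mu=\mu$.

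Let $\pi$ be a unitary representation of $\GG$ on $\cH$ such that
\begin{equation}\label{e:B}
\|\pi(h)-1\|\leq B\,d(h,1),\qquad B\geq2.
\end{equation}
Set $\cL_\pi u(x)=\sum_{\sigma y=x}J(y)\pi(\bc(y))u(y)$. This operator has norm at most one on $L^\infty$ and on $L^2=L^2(\tilde\mu;\cH)$. Pairing preimages gives the Lasota--Yorke inequality
\begin{equation}\label{e:LY}
|\cL_\pi u|_\theta\leq\theta|u|_\theta+CB\|u\|_\infty.
\end{equation}
Since $\langle\cL_\pi u,u\rangle_{L^2}=\langle\pi(\bc)u,u\circ\sigma\rangle_{L^2}$, we also have
\begin{equation}\label{e:energy}
\cE(u):=\re\langle(1-\cL_\pi)u,u\rangle_{L^2}=\tfrac12\|u\circ\sigma-\pi(\bc)u\|_{L^2}^2.
\end{equation}

\subsection{The Laplace transform of the correlation function}

Let $\lambda$ be the left regular representation of $G\times\Gamma$. On $\cB(L^2(G\times\Gamma))$, define
\[
\cL_su(x)=\sum_{\sigma y=x}J(y)e^{-sr(y)}\lambda(c^G(y),\omega(y))u(y).
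\]
Its spectral radius is less than one if $\re s>0$. For $s=ib$ it equals $\cL_\pi$ with $\pi(\tau,h)=e^{ib\tau}\lambda(h)$.

From now on, replace $\ff$ by $e_\xi\ff/\mathsf h$ and $\bg$ by $\bg/e_\xi$. Let $\bar\ff$ be the $\mu$-conditional expectation of $\ff$ given $(x_i)_{i\geq0}$. By bounded distortion, it is Lipschitz on $\Sigma^+$, together with its derivatives along $\R\times G$. Freezing the remote past, write $\bg=\sum_{m\geq0}\bg_m$, where $\bg_m$ depends only on $(x_i)_{i\geq-m}$ and is $O(\theta^m)$. Put
\[
u_s=\int e^{s\tau}\bar\ff\dd\tau,\qquad g_{m,s}=\int e^{-s\tau}\bg_m\circ\sigma^m\dd\tau.
\]
Both are maps from $\Sigma^+$ to functions on $G\times\Gamma$. With $[u,v](\gamma)=\int_{G\times\Gamma}u(h)v(h\gamma^{-1})\dd h$, define an $\ell^2(\Gamma)$-valued operator by
\begin{equation}\label{e:Xi}
\Xi_su=\frac1{\bar r}\sum_{m\geq0}\int\mathsf h(x)\sum_{\sigma^my=x}\Big(J_me^{-sr_m}\big[\lambda(c_m^G,\omega_m)u,\,g_{m,s}\big]\Big)(y)\dd\mu(x).
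\end{equation}
Its $m$-th term is $O(\theta^m)$, and each $s$-derivative costs a factor $O(1+m)$. So $\Xi_s$ and each of its derivatives are bounded on $0\leq\re s\leq1$. It commutes with right translations by $\Gamma$.

\begin{lemma}\label{l:laplace}
There is a function $\cC^*\colon\R\to\ell^2(\Gamma)$, of size $O(1+|t|)$ and vanishing for $t\ll0$, such that
\begin{gather*}
\cC_{f,g}(t,\gamma)=e^{\beta(\xi)t-\xi(\gamma)}\big(\cC^*(t,\gamma)+O(e^{-ct})\big)\qquad(t\geq1,\ \gamma\in\Gamma),\\
\int_\R e^{-st}\cC^*(t)\dd t=\Xi_s(1-\cL_s)^{-1}u_s\qquad(\re s>0).
\end{gather*}
\end{lemma}

\begin{proof}
In terms of the new $\ff,\bg$, formula \eqref{e:unfold} acquires the factor $e^{\beta(\xi)t-\xi(\gamma)}$, and its $n$-th term is integrated against $\mathsf h\,e_\xi(\bc_n)\mu$. For $n\geq0$ and a function $\Psi$ on $\Sigma^+$,
\begin{equation}\label{e:tilt}
\int\Psi\,\mathsf h\,e_\xi(\bc_n)\dd\mu=\int\mathsf h(x)\sum_{\sigma^ny=x}J_n(y)\Psi(y)\dd\mu(x).
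\end{equation}
In particular these measures have bounded mass. Insert $\bg=\sum\bg_m$, and let $\cC^*$ be the sum of the terms with $0\leq m\leq n$. The others sum to $O(e^{-ct})$, because $n\geq ct-C$. In the terms kept, only $\ff$ depends on the past of $x$, so we may replace it by $\bar\ff$. By \eqref{e:tilt}, the Laplace transform of the term $(m,n)$ is the $m$-th term of \eqref{e:Xi} applied to $\cL_s^{n-m}u_s$. It remains to sum over $m$ and $n$.
\end{proof}

When $\xi=0$, each estimate on $u_s$ or $\Xi_s$ used below involves a single norm $\|f\|_k$ or $\|g\|_k$. This accounts for the continuity statements in the theorems, and we do not repeat it.

\subsection{Quasimodes and holonomy}

Fix $x_*\in\Sigma$. Holonomies are computed from $\widehat w(x_*)$, for loops based at its projection $z_*\in M_0$.

\begin{proposition}\label{p:quasi}
Let $\pi$ satisfy \eqref{e:B}, and let $u\in\cB(\cH)$ satisfy $\|u\|_\infty\leq1$, $|u|_\theta\leq B$ and $\cE(u)\leq\eps$. Put $v=u(x_*)$. The following hold, with constants independent of $\pi,B,u,\eps$.
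\begin{enumerate}
\item[(i)] $\|\pi(\hol\ell)v-v\|\leq C_kB\eps^c$ for every loop $\ell$ at $z_*$ with at most $k$ legs.
\item[(ii)] $\|v\|\geq\|u\|_\infty-CB\eps^c$.
\item[(iii)] If $\pi$ is trivial on $\R\times G$, then $\|u-v\|_\infty\leq CB\eps^c$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $0<\eps<1$.

\emph{Step 1. Invariance along the flow.} The function $u\circ\sigma-\pi(\bc)u$ is $CB$-Lipschitz, and cylinders of length $n$ have measure at least $e^{-Cn}$. By \eqref{e:energy}, its supremum is at most $Ce^{Cn}\eps^{1/2}+CB\theta^n$ for every $n$. Optimizing,
\begin{equation}\label{e:sup}
\|u\circ\sigma-\pi(\bc)u\|_\infty\leq CB\eps^c.
\end{equation}
Now let $n=\lceil|\log\eps|\rceil+n_0$, with $n_0$ a large constant. Write $\approx$ for equality up to $CB\eps^c$, where $c$ may decrease. Sums of $O(n)$ such errors, and errors $O(Be^{-cn})$, are again of this form.

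A \emph{code} of $z\in M_0$ is a pair $(x,\tau)\in\Sigma\times[0,\max r]$ which is mapped to $z$. To it we attach the vector $\tilde u(x,\tau)=[\widehat\psi_\tau\widehat w(x),u(x)]$ in the fiber at $z$ of $\widehat P\times_\pi\cH$. By \eqref{e:sup}, $\tilde u$ is parallel, up to $\approx$, along orbit segments of length $O(n)$ of the suspension.

\emph{Step 2. Points asymptotic to $O$.} Since $O$ has a unique preimage, compactness gives a neighborhood $\mathcal U$ of $O$ with the following property. If $\varphi_tz\in\mathcal U$ for all $t\geq Cn$, then every code of $z$ follows the periodic sequence of $O$ from an index $O(n)$ on.

Suppose that $z$ and $z'\in W^s_{\rm loc}(z)$ are two such points, and choose any codes for them. The two codes are forward asymptotic to the same point of the preimage of $O$. At a suitable time $O(n)$, their images are therefore $O(e^{-cn})$-close in $\Sigma\times[0,\max r]$. At that time the two values of $\tilde u$ correspond under stable transport, up to $O(Be^{-cn})$. Stable transport commutes with the flow. By Step 1, the values of $\tilde u$ at the original codes thus correspond under stable transport, up to $\approx$. Reversing time gives the same statement for unstable legs.

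\emph{Step 3. Arbitrary points.} Take codes of two nearby points $z,z'$. Modify them outside $[-n,n]$ so that they follow the sequence of $O$ outside $[-2n,2n]$. The new codes represent points $z_1,z_1'$ which are $O(e^{-cn})$-close to $z,z'$. Step 2 applies to the stable leg and to the unstable leg of the bracket path from $z_1$ to $z_1'$. Step 1 applies to its orbit leg, if the code of the end is obtained by flowing the code of the start. So the values of $\tilde u$ at the new codes correspond along this path, up to $\approx$. By H\"older continuity of $u$, $\widehat w$ and the transport, the same holds for the original codes and the bracket path from $z$ to $z'$.

Now cut $\ell$ into short legs, and choose a code for each vertex, with $(x_*,0)$ at both ends. This proves (i).

\emph{Step 4.} Given $x\in\Sigma^+$, choose $y$ with $\sigma^ny=x$ and $d_\theta(y,x_*)\leq C\theta^n$. By \eqref{e:sup}, $u(x)\approx\pi(\bc_n(y))v$, which gives (ii). In case (iii), each of the finitely many values of $\omega$ is the last component of a holonomy. So $\pi(\bc_n(y))v\approx v$ by (i).
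\end{proof}

\section{Nilpotent extensions of Anosov flows}\label{s:low}

In this section $\Gamma$ is torsion-free nilpotent and $\xi$ is a critical point of $\beta$. We restrict $\cL_s$ to $G$-invariant functions, that is to $\cB=\cB(\ell^2)$ with $\ell^2=\ell^2(\Gamma)$. Our aim is to describe the singularity of $(1-\cL_s)^{-1}$ at $s=0$.

\subsection{Rapidly decreasing kernels}

Let $\sA$ be the convolution algebra of functions on $\Gamma$ which decay faster than any power of $|\gamma|$. Its unit is the Dirac mass $\mathbf 1_e$, and it acts on $\ell^2$ by left convolution. For $\mathsf a\in\sA$, we call $\sum_\gamma\mathsf a(\gamma)$ the \emph{mass} of $\mathsf a$. Mass is multiplicative.

We use a classical commutator argument, compare \cite{Jo}. Let $\mathsf d$ be multiplication by $|\gamma|$. Let $T(s)$ be a family of operators between any of the spaces $\ell^2$ and $\cB$, with $s$ in a disc or a closed half-disc. Call it \emph{regular} if $e^{iy\mathsf d}T(s)e^{-iy\mathsf d}$ is smooth in norm as a function of $s$ and $y\in\R$.

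\begin{lemma}\label{l:reg}
Products and inverses of regular families are regular. The families $\cL_s$ and $\Xi_s$, and smooth $\sA$-valued families, are regular. A regular family on $\ell^2$ which commutes with right translations is a smooth $\sA$-valued family.
\end{lemma}

\begin{proof}
The first claim holds because multiplication and inversion are smooth. The operator $e^{iy\mathsf d}\lambda(\gamma)e^{-iy\mathsf d}$ is $\lambda(\gamma)$ followed by multiplication by $\gamma'\mapsto e^{iy(|\gamma'|-|\gamma^{-1}\gamma'|)}$. Its $k$-th derivative thus has norm at most $|\gamma|^k$. This gives the second claim; for $\Xi_s$, use $|\omega_m|\leq Cm$ in \eqref{e:Xi}.

If $T$ is regular, then $e^{iy\mathsf d}T(s)\mathbf 1_e$ is smooth, so $\mathsf d^kT(s)\mathbf 1_e$ is smooth in $s$ for every $k$. By polynomial growth, weighted $\ell^2$ norms control weighted $\ell^1$ norms. This proves the last claim.
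\end{proof}

\subsection{A Grushin problem}

View $\ell^2$ as the constant functions in $\cB$, and set
\[
\Pi u=\int u\dd\tilde\mu,\qquad A_s=1-\cL_s+\Pi.
\]

\begin{lemma}
The operator $A_s$ is invertible on $\cB$ for $s$ near $0$.
\end{lemma}

\begin{proof}
We show that $A_0+y$ is bounded below, uniformly in $y\geq0$. As it is invertible for large $y$, the continuity method then shows that $A_0$ is invertible.

Let $\|u\|_\theta=1$, and suppose that $\eps=\|(A_0+y)u\|_\theta$ is small. By \eqref{e:LY}, $(1-\theta)|u|_\theta\leq C\|u\|_\infty+\eps$, so $\|u\|_\infty\geq c$. On the other hand,
\[
\cE(u)+\|\Pi u\|^2\leq\re\langle(A_0+y)u,u\rangle_{L^2}\leq\eps.
\]
By Proposition~\ref{p:quasi}(iii), $u$ is within $C\eps^c$ of a constant, hence of $\Pi u$. Thus $\|u\|_\infty\leq C\eps^c$, which bounds $\eps$ from below.
\end{proof}

Define $K(s)=\Pi A_s^{-1}|_{\ell^2}$ and $\Lambda(s)=1-K(s)$. By Lemma~\ref{l:reg}, these are holomorphic $\sA$-valued functions near $0$. They are real for real $s$. When $\re s>0$, the operator $A_s-\Pi=1-\cL_s$ is invertible. Hence so is $\Lambda(s)$, and
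\begin{equation}\label{e:grushin}
(1-\cL_s)^{-1}=A_s^{-1}+A_s^{-1}\Lambda(s)^{-1}\Pi A_s^{-1}.
\end{equation}

\begin{lemma}\label{l:K}
We have $\|K(0)\|_{\ell^2\to\ell^2}\leq1$. If $\mathsf a\in\sA$ has zero mass, then $\|K(0)^m\mathsf a\|_{\ell^2\to\ell^2}\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Write $K,\Lambda$ for the values at $0$. For $v\in\ell^2$, let $u=A_0^{-1}v$. Then $\Pi u=Kv$ and $(1-\cL_0)u=\Lambda v$. Therefore
\begin{equation}\label{e:accr}
\re\langle\Lambda v,Kv\rangle=\cE(u)\geq0,\qquad\re\langle\Lambda v,v\rangle=\|\Lambda v\|^2+\cE(u).
\end{equation}
Since $K+\Lambda=1$, the first relation shows that $S=K-\Lambda$ has norm at most one. So does $K=(1+S)/2$. Moreover $K^m\Lambda=2^{-m-1}(1+S)^m(1-S)$, whence
\[
\|K^m\Lambda\|\leq2^{-m-1}\sum_j\Big|\binom mj-\binom m{j-1}\Big|\leq Cm^{-1/2}.
\]

Now take $v=(K^*)^mv_0$ with $\|v_0\|\leq1$. Then $\re\langle\Lambda v,v\rangle\leq\|\Lambda^*v\|\leq Cm^{-1/2}$. By \eqref{e:accr}, both $\cE(u)$ and $\|v-\Pi u\|^2=\|\Lambda v\|^2$ are $O(m^{-1/2})$. Also $\|u\|_\theta\leq C$. Parts (i) and (iii) of Proposition~\ref{p:quasi} give $\|\lambda(\gamma)v-v\|\leq C_\gamma m^{-c}$ for each $\gamma$. Taking adjoints, $\|K^m(\lambda(\gamma)-1)\|\to0$. An element of zero mass acts as $\sum_\gamma\mathsf a(\gamma)(\lambda(\gamma)-1)$, so dominated convergence concludes the proof.
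\end{proof}

For $\zeta\in\Hom(\Gamma,\R)=\fv_1^*$, put $\widehat\Lambda(s,\zeta)=\sum_\gamma\Lambda(s)(\gamma)e^{i\zeta(\gamma)}$.

\begin{lemma}\label{l:symbol}
The Hessian $\beta''=\beta''(\xi)$ is positive definite, and
\[
\widehat\Lambda(s,\zeta)=\tilde r\big(s+\tfrac12\beta''(\zeta,\zeta)\big)+O(|s|^2+|s||\zeta|+|\zeta|^3).
\]
\end{lemma}

\begin{proof}
As $\xi$ is critical, $\zeta(\omega)$ has zero $\tilde\mu$-mean, and its asymptotic variance is $\tilde r\beta''(\zeta,\zeta)$. If this vanishes, then $\zeta(\omega)=\Psi\circ\sigma-\Psi$ with $\Psi$ Lipschitz. For every real $y$, the function $e^{iy\Psi}$ then satisfies $\cE=0$ for the representation $e^{iy\zeta}$ of $\Gamma$. By Proposition~\ref{p:quasi}(i), this representation is trivial. Hence $\zeta=0$.

Let $\cL_{s,\zeta}$ be the scalar transfer operator with weight $Je^{-sr+i\zeta(\omega)}$, and let $A_{s,\zeta}=1-\cL_{s,\zeta}+\Pi$. It is invertible near $(0,0)$, and
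\begin{equation}\label{e:scalar}
A_{0,0}^{-1}1=1,\qquad\Pi A_{0,0}^{-1}=\Pi.
\end{equation}
By the proof of Lemma~\ref{l:reg}, $A_s^{-1}\mathbf 1_e$ is Lipschitz with values in $\ell^1$. Summation against $e^{i\zeta}$ intertwines $A_s$ and $A_{s,\zeta}$, so $\widehat\Lambda=1-\Pi A_{s,\zeta}^{-1}1$. Differentiating and using \eqref{e:scalar}, we get $\partial_s\widehat\Lambda(0,0)=\tilde r$.

By analytic continuation, the leading eigenvalue of $\cL_{s,\zeta}$ equals $1$ when
\[
s=\beta(\xi+i\zeta)-\beta(\xi)=-\tfrac12\beta''(\zeta,\zeta)+O(|\zeta|^3).
\]
The eigenfunction $u$ with $\Pi u=1$ then solves $A_{s,\zeta}u=1$. So $\widehat\Lambda$ vanishes on this graph, which gives the expansion.
\end{proof}

\subsection{Heat calculus}\label{s:heat}

A differential operator $\mathsf P$ on $\fn$ with polynomial coefficients has \emph{weight} $k$ if $\mathsf P(\phi\circ\delta_R)=R^k(\mathsf P\phi)\circ\delta_R$ for all $R\neq0$. Degrees of polynomials also refer to $\delta_R$. For $y\in\fn$, let $L_y\phi(x)=\partial_\eps|_{\eps=0}\,\phi((-\eps y)\cdot x)$. By the Baker--Campbell--Hausdorff formula, if $y\in\fv_j$, then $L_y$ is a finite sum of operators of weights at least $j$. Its part $L_y^\circ$ of weight $j$ is the corresponding right-invariant vector field for the graded product
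\[
x\circ y=\lim_{R\to\infty}\delta_{1/R}(\delta_Rx\cdot\delta_Ry).
\]
Every $\delta_R$ is an automorphism of this product. Let $y_j$ denote the $\fv_j$-component of $y$, and let $(e_i)$ be a basis of $\fv_1$. Define
\begin{equation}\label{e:D}
\cD=\frac12\sum_{i,j}\beta''_{ij}L^\circ_{e_i}L^\circ_{e_j}+L_Y^\circ,\qquad Y=-\frac1{\tilde r}\sum_{y\in\Gamma}\Lambda(0)(y)\,y_2\in\fv_2.
\end{equation}

The operator $\cD$ has weight $2$ and generates a convolution semigroup of probability measures $p_t$ on $(\fn,\circ)$. We recall the standard properties of $p_t$, compare \cite[Chapter 1.G]{FS}. Extended by zero to $t<0$, it is a fundamental solution of $\partial_t-\cD$. Since $\fv_1$ generates the Lie algebra, H\"ormander's theorem shows that it is smooth away from $(0,0)$. It satisfies $p_{R^2t}(\delta_Rx)=|R|^{-D}p_t(x)$. Together with flatness at $t=0$, $x\neq0$, this shows that $p:=p_1$ is a Schwartz function. By the support theorem \cite{SV}, the open set $\{p_{1/2}>0\}$ is dense. Hence $p(0)=\int p_{1/2}(x)p_{1/2}(-x)\dd x>0$.

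For $j\geq0$, let $\sH_j$ be the space of functions $t^{-(D+j)/2}\phi(\delta_{1/\sqrt t}x)$ on $\{t>0\}\times\fn$, where $\phi\in\mathcal S(\fn)$ satisfies $\phi\circ\delta_{-1}=(-1)^j\phi$ and has vanishing moments in degrees less than $j$. Thus $p_t\in\sH_0$. The moment condition is what rules out logarithms in the expansion.

\begin{lemma}\label{l:H}
An operator of weight $k\geq0$ maps $\sH_j$ to $\sH_{j+k}$, and $\partial_t$ maps $\sH_j$ to $\sH_{j+2}$. The map $\partial_t-\cD\colon\sH_j\to\sH_{j+2}$ is onto.
\end{lemma}

\begin{proof}
The transpose of an operator of weight $k$ lowers degrees by $k$, which gives the first claim. A moment of degree $i$ of an element of $\sH_j$ is a multiple of $t^{(i-j)/2}$. It is constant for $i=j$, and zero for $i=j+1$ by parity. This gives the second claim.

Let $v\in\sH_{j+2}$ and $\phi=v(1)$. We set $u(t)=\int_0^tp_{t-\tau}*v(\tau)\dd\tau$, with convolution taken in $(\fn,\circ)$. For $\tau\geq t/2$, the integrand is bounded in $\mathcal S(\fn)$, because $p_{t-\tau}$ has bounded moments. For $\tau=\eps^2\leq t/2$, it equals
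\[
\eps^{-j-2}\int p_{t-\tau}\big(x\circ(-\delta_\eps y)\big)\phi(y)\dd y.
\]
Keep $t-\tau$ fixed and expand $p_{t-\tau}(x\circ(-\delta_\eps y))$ in $\eps$. The coefficient of $\eps^i$ is a polynomial of degree $i$ in $y$, so the terms with $i<j+2$ integrate to zero. Hence the integrand is again bounded in $\mathcal S(\fn)$. Thus $u$ is well defined and $(\partial_t-\cD)u=v$. Scaling gives its homogeneity, and convolution with $p_{t-\tau}$ preserves parity and the vanishing of moments. So $u\in\sH_j$.
\end{proof}

Let $S^m$ be the space of smooth functions $u$ on $\R\times\fn$, vanishing for $t\leq1$, such that for each $i$ the family $t^{i+(D+m)/2}(\partial_t^iu)(t,\delta_{\sqrt t}\,\cdot)$ is bounded in $\mathcal S(\fn)$. Operators of weight $k$ map $S^m$ to $S^{m+k}$, and $\partial_t$ maps it to $S^{m+2}$. Word length and Euclidean norm on $\Gamma$ are polynomially comparable, so
\begin{equation}\label{e:l1}
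\sum_{\gamma\in\Gamma}(1+|\gamma|)^A|u(t,\gamma)|=O(t^{C_A-m/2})\qquad(u\in S^m),
\end{equation}
with $C_A$ independent of $m$.

The map $x\mapsto\delta_{1/\sqrt t}(y^{-1}\cdot\delta_{\sqrt t}x)$ and its inverse are polynomial in $(x,y,t^{-1/2})$. So translation by $y$ preserves $S^m$, with bounds polynomial in $y$. Taylor's formula along $\eps\mapsto(-\eps y)\cdot x$ then gives
\begin{equation}\label{e:taylor}
u(t,y^{-1}x)-\sum_{k<n}\frac1{k!}L_y^ku(t,x)\in S^{m+n}\qquad(u\in S^m),
\end{equation}
again with bounds polynomial in $y$. The same applies to right translations.

For $\mathsf a\in\sA$, put $(\mathsf a*u)(t,x)=\sum_{y\in\Gamma}\mathsf a(y)u(t,y^{-1}x)$. Sorting \eqref{e:taylor} by weight gives operators $\mathsf P_k(\mathsf a)$ of weight $k$ such that
\[
\mathsf a*u-\sum_{k<n}\mathsf P_k(\mathsf a)u\in S^{m+n}.
\]
The operator $\mathsf P_0(\mathsf a)$ is the mass of $\mathsf a$. If $\sum\mathsf a(y)y_1=0$, all terms linear in $y_1$ cancel, so
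\begin{equation}\label{e:P2}
\mathsf P_1(\mathsf a)=0,\qquad\mathsf P_2(\mathsf a)=\sum_y\mathsf a(y)\big(\tfrac12(L^\circ_{y_1})^2+L^\circ_{y_2}\big).
\end{equation}

Finally, let $\mathcal F$ be a bounded fundamental domain for $\Gamma$. For $u\in S^0$, \eqref{e:taylor} with $n=1$ gives
\begin{equation}\label{e:riemann}
\Big|\sum_{\gamma\in\Gamma}u(t,\gamma)-\int_\fn u(t,x)\dd x\Big|\leq\int_\fn\sup_{y\in\mathcal F}|u(t,y^{-1}x)-u(t,x)|\dd x=O(t^{-1/2}).
\end{equation}

\subsection{The singularity at zero}

Below, a function of $s$ is called \emph{smooth} if it extends smoothly to a closed half-disc $\{\re s\geq0,\ |s|\leq s_0\}$.

\begin{proposition}\label{p:inv}
There are $q_j\in\sH_j$, with $q_0=p_t/\tilde r$, and $q\in S^0$, such that $q-\sum_{j<n}q_j$ agrees for large $t$ with an element of $S^n$, for each $n$. Moreover, with $Q(s)=\int e^{-st}q(t)|_\Gamma\dd t$,
\[
\Lambda(s)^{-1}=Q(s)W(s)+W_1(s)\qquad(\re s>0,\ |s|\leq s_0),
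\]
where $W,W_1$ are smooth with values in $\sA$, and $W(0)$ has mass one.
\end{proposition}

\begin{proof}
\emph{Step 1. A formal solution.} Write $\Lambda(s)=\sum\Lambda_is^i$ and $\mathcal P_j=\sum_{2i+k=j}\mathsf P_k(\Lambda_i)\partial_t^i$. By Lemma~\ref{l:symbol}, \eqref{e:D} and \eqref{e:P2},
\[
\mathcal P_0=\mathcal P_1=0,\qquad\mathcal P_2=\tilde r(\partial_t-\cD).
\]
Starting from $q_0=p_t/\tilde r$, Lemma~\ref{l:H} lets us solve successively
\[
\mathcal P_2q_j=-\sum_{i<j}\mathcal P_{j+2-i}\,q_i,\qquad q_j\in\sH_j.
\]
Let $\varsigma$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. As $T\to\infty$, $\varsigma(t/T)q_j\to0$ in $S^{j-1}$. So $q=\sum_j\varsigma(t/T_j)q_j$ has the stated expansion if $T_j\geq1$ grows fast enough. By construction,
\[
\sum_{i<n}\Lambda_i*\partial_t^iq\in S^{2n}\quad\text{and}\quad\partial_t^nq\in S^{2n}\qquad\text{for all }n.
\]

\emph{Step 2. The error is smooth and has zero mass at $s=0$.} Write $\Lambda(s)=\sum_{i<n}\Lambda_is^i+s^n\widetilde\Lambda_n(s)$. Then $\Lambda Q$ is the Laplace transform of the first function above, plus $\widetilde\Lambda_n$ times that of the second. Since $n$ is arbitrary, \eqref{e:l1} shows that
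\[
E(s):=1-\Lambda(s)Q(s)
\]
is smooth with values in $\sA$. By \eqref{e:riemann}, $\sum_\gamma q(t,\gamma)\to1/\tilde r$. So the mass of $sQ(s)$ tends to $1/\tilde r$ as $s\downarrow0$. The mass of $\Lambda(s)$ is $\tilde rs+O(s^2)$. Hence $E(0)$ has zero mass.

\emph{Step 3. Removing the error.} By Lemma~\ref{l:K}, we can fix $m$ such that $\|K(s)^mE(s)\|\leq1/2$ on $\ell^2$, first for $s=0$ and then on a small half-disc. By Lemma~\ref{l:reg}, $W=(1-K^mE)^{-1}$ is smooth with values in $\sA$. Its mass at $0$ is one. For $\re s>0$ we have
\[
\Lambda^{-1}=Q+\Lambda^{-1}E,\qquad\Lambda^{-1}=\sum_{j<m}K^j+\Lambda^{-1}K^m.
\]
Inserting the second identity in the right-hand side of the first gives
\[
\Lambda^{-1}(1-K^mE)=Q+\sum_{j<m}K^jE.
\]
Multiplying on the right by $W$ proves the proposition.
\end{proof}

\section{Galois covers of isometric extensions}\label{s:proofs}

\subsection{High-frequency estimates}

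For an irreducible representation $\rho$ of $G$, let $\cH_\rho\subset L^2(G\times\Gamma)$ be its isotypic subspace, and let $|\rho|$ be the norm of $d\rho$.

\begin{proposition}\label{p:high}
Suppose that $\Gamma$ is nilpotent, that $H=G$, and that \textup{(D)} holds. Let $b_0>0$. If $\rho$ is non-trivial or $|b|\geq b_0$, then $1-\cL_{ib}$ is invertible on $\cB(\cH_\rho)$, and its inverse has norm at most $C(1+|b|+|\rho|)^C$.
\end{proposition}

\begin{proof}
The representation $\pi(\tau,h)=e^{ib\tau}\lambda(h)$ on $\cH_\rho$ satisfies \eqref{e:B} with $B=C(1+|b|+|\rho|)$. We claim that for each $v\in\cH_\rho$ there is a loop $\ell$ at $z_*$, with a bounded number of legs, such that
\begin{equation}\label{e:move}
\|\pi(\hol\ell)v-v\|\geq cB^{-C}\|v\|.
\end{equation}

Suppose first that $\rho$ is non-trivial on the semisimple group $G'=[G,G]$. The group of holonomies projects densely to $G$. Since $\Gamma$ is nilpotent, a high enough term of its lower central series lies in $\{0\}\times G'\times\{e\}$. This term is dense in $G'$, because $[G',G']=G'$.

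By the Solovay--Kitaev theorem (see \cite[Appendix A]{Do02}), a dense subgroup of $G'$ contains a finite set whose words of length at most $C\delta^{-C}$ are $\delta$-dense, for all $0<\delta<1$. The average of $\pi$ over $G'$ is zero, so some element of $G'$ moves $v$ by at least $\|v\|$. Approximate it within $1/(2B)$ by such a word. One of the letters then satisfies \eqref{e:move}.

Otherwise $\rho$ is a character, and $\R\times G$ acts by a character $\chi$ with $c\leq|\chi|\leq B$. Apply (D) to $\chi$, or to a bounded power of $\chi$ if $|\chi|<1$. Project the resulting loop to $M_0$, and join it to $z_*$ by a bounded number of legs. Its holonomy has trivial $\Gamma$-component, so \eqref{e:move} holds.

Now let $\|u\|_\infty=1$ and $\eps=\|(1-\cL_{ib})u\|_\theta$. By \eqref{e:LY}, $|u|_\theta\leq C(B+\eps)$. Also $\cE(u)\leq\eps$. Parts (i) and (ii) of Proposition~\ref{p:quasi}, together with \eqref{e:move}, force $\eps\geq cB^{-C}$. Therefore
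\[
\|u\|_\theta\leq CB^C\|(1-\cL_{ib})u\|_\theta.
\]
By \eqref{e:LY}, the spectral radius of $\cL_{ib}$ is at most one. If $1$ were in the spectrum, it would be a boundary point, hence an approximate eigenvalue. The last estimate excludes this.
\end{proof}

\subsection{Proof of the expansions}

We prove the expansions in Theorems~\ref{t2}, \ref{t3} and~\ref{t4} together. Theorem~\ref{t1}(i) is the case $G=\{1\}$, by Lemma~\ref{l:curv}. By \S\ref{s:red}, we may assume that $\Gamma$ is torsion-free nilpotent. Let $\xi$ be a critical point of $\beta$, with $\xi=0$ if the drift vanishes.

Decompose $\ff$ into isotypic components, and accordingly $u_s=\sum u_{s,\rho}$ and $\cC^*=\sum\cC^*_\rho$. The Fourier transform of $\cC_\rho^*$ is the distributional limit of its Laplace transform as $\re s\downarrow0$. Since $\bar\ff$ is smooth along $\R\times G$, the functions $u_{ib,\rho}$ and their $b$-derivatives decay faster than any power of $|b|+|\rho|$. By Proposition~\ref{p:high} and the resolvent identity, each $b$-derivative of $(1-\cL_{ib})^{-1}$ grows at most polynomially in the range of that proposition. Integrating by parts in $b$, we find
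\[
\sum_{\rho\neq1}\|\cC_\rho^*(t)\|_{\ell^2}=O(t^{-\infty}).
\]
In the same way, the Fourier transform of $\cC_1^*$ agrees with a Schwartz function outside any neighborhood of $b=0$. Note that $\cC_1^*$ involves only the $G$-averages of $f$ and $g$.

Near $s=0$, formula \eqref{e:grushin} and Proposition~\ref{p:inv} show that the Laplace transform of $\cC_1^*$ is $\mathsf a(s)Q(s)\mathsf b(s)$ plus a smooth $\ell^2$-valued function, where
\[
\mathsf a(s)=\Xi_sA_s^{-1}\mathbf 1_e,\qquad\mathsf b(s)=W(s)\,\Pi A_s^{-1}u_{s,1}.
\]
These are smooth with values in $\sA$, by Lemma~\ref{l:reg}. Multiply $\mathsf a(ib)$ and $\mathsf b(ib)$ by a cutoff of small support equal to one near $b=0$. Let $w_+,w_-\in\mathcal S(\R;\sA)$ be the inverse Fourier transforms of the two products. Then, uniformly on $\Gamma$,
\[
\cC^*=w_+*q*w_-+O(t^{-\infty}),
\]
with convolution on $\R\times\Gamma$.

The main term is an integral of $q(t-\tau,y^{-1}\gamma y'^{-1})$ against a rapidly decreasing function of $(\tau,y,y')$. The region $|\tau|>t/2$ contributes $O(t^{-\infty})$. On the rest, apply Taylor's formula in $\tau$, and \eqref{e:taylor} in $y$ and $y'$. Then insert the expansion of $q$. By Lemma~\ref{l:H}, we obtain $v_j\in\sH_j$ such that
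\begin{equation}\label{e:final}
\cC^*(t,\gamma)=\sum_{j<N}v_j(t,\gamma)+O(t^{-(D+N)/2})
\end{equation}
uniformly in $\gamma$. The term $v_0$ is $p_t/\tilde r$ times the masses of $\mathsf a(0)$ and $\mathsf b(0)$. By \eqref{e:scalar} and \eqref{e:Xi}, these masses are respectively
\[
\frac1{\bar r}\lim_{m\to\infty}\int\mathsf h(x)\sum_{\sigma^my=x}J_m(y)\int_\GG\sum_{i\leq m}(\bg_i\circ\sigma^m)(y,h)\dd h\dd\mu(x)
\quad\text{and}\quad\iint\bar\ff\dd h\dd\tilde\mu.
\]
They are the integrals of $\bg$ and of $\ff$ against Haar measure times a measure on $\Sigma$ which charges every cylinder. As $\Theta$ is onto, they define Radon measures of full support on $P$. For $\xi=0$ they equal $\int g\dd\nu$ and $\bar r\int f\dd\nu$, and $\tilde r=\bar r$.

With $\phi_j=v_j(1)$, Lemma~\ref{l:laplace} and \eqref{e:final} give \eqref{e:unif}. At $\gamma=e$ the odd terms vanish, since $\phi_j(0)=(-1)^j\phi_j(0)$. As $p(0)>0$, this gives the expansions in Theorems~\ref{t2} and~\ref{t4}. \qed

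\subsection{Fast decay}

If the drift is non-zero, choose $\xi$ with $\beta(\xi)<0$. Lemma~\ref{l:laplace} then gives exponential decay.

Suppose next that $\beta$ has no critical point. The closed convex set $\{\beta\leq0\}$ is then unbounded, so it contains a ray $\R_+\xi$ with $\xi\neq0$. By the variational principle, $\eta_\xi$ has non-positive integral on every closed orbit. Thus $\xi(\omega)$ has non-positive sum on every cycle of the graph of $\Sigma$. Removing cycles from a path, we get $\xi(\omega_n)\leq C$ for all $n\geq0$. So a primitive of $\eta_\xi$ on $M$ increases by a bounded amount along forward orbits. As this primitive is unbounded, the last assertion of Theorem~\ref{t4} follows.

To finish the proof of Theorems~\ref{t1} and~\ref{t2}, it suffices by \eqref{e:unfold} to prove the following.

\begin{lemma}
If $\Gamma$ does not have polynomial growth, then $\sup_\gamma\mu(\omega_n=\gamma)=O(n^{-\infty})$.
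\end{lemma}

\begin{proof}
Take $\xi=0$, and let $\cL=\cL_0$ act on $\cB(\ell^2)$. Put $\mathcal M=(1+\cL)/2$, $u_n=\mathcal M^n\mathbf 1_e$ and $a_n=\|u_n\|_{L^2}^2$. Each $u_n(x)$ is a probability vector. For $C$ large, $\cL$ preserves the cone of non-negative $u$ such that $u(x)\leq e^{Cd_\theta(x,x')}u(x')$ whenever $x_0=x_0'$. Hence $\|u_n\|_\theta\leq C\sqrt{a_n}$. Since $\cL$ is an $L^2$-contraction, $\cE(u_n)\leq2(a_n-a_{n+1})$.

Let $\eps_n=1-a_{n+1}/a_n$ and $v=u_n(x_*)$. If $\eps_n$ is smaller than a fixed constant, Proposition~\ref{p:quasi} applied to $u_n/\|u_n\|_\infty$ gives
\[
\|v\|\geq\tfrac12\sqrt{a_n},\qquad\|\lambda(\gamma)v-v\|\leq C|\gamma|\eps_n^c\|v\|.
\]
For $R\leq\eps_n^{-c}/(2C)$, the average of $\lambda(\gamma)v$ over $B_R$ therefore has norm at least $\|v\|/2$. By Young's inequality, its norm is at most $|B_R|^{-1/2}$. Thus $|B_R|\leq16/a_n$.

Since $|B_R|$ grows faster than any power, we obtain $\eps_n\geq c_Aa_n^{1/A}$ for every $A$. This also holds when $\eps_n$ is not small, because $a_n\leq1$. So $a_{n+1}\leq a_n-c_Aa_n^{1+1/A}$, which gives $a_n=O(n^{-A})$. Hence $\|u_n\|_\infty=O(n^{-\infty})$. Finally, rearranging non-negative terms,
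\[
2^{N+1}\sum_n\binom{n+N}N\cL^n\mathbf 1_e=\sum_n\binom{n+N}N\mathcal M^n\mathbf 1_e.
\]
The right-hand side is bounded, so $\cL^n\mathbf 1_e=O(n^{-N})$ pointwise. It remains to note that $\mu(\omega_n=\gamma)=\int(\cL^n\mathbf 1_e)(x)(\gamma)\dd\mu(x)$.
\end{proof}

\subsection{Necessity of the hypotheses}

We prove the converse in Theorem~\ref{t3}. Assume \eqref{e:unif} with $N=1$. Choose $\varrho\geq0$ in $C^\infty_{\comp}(M)$ whose translates sum to one, and a ball $\Omega\subset\fn$ with $\int_\Omega p$ close to $1$. Let $\varrho_t$ be the sum of the functions $\varrho(\cdot\,\gamma^{-1})$ over $\gamma\in\Gamma\cap\delta_{\sqrt t}\Omega$. By \eqref{e:riemann}, there are $O(t^{D/2})$ terms.

We sum \eqref{e:unif} over these $\gamma$. For $f$ of integral one with $\|f\|_k$ bounded, we get
\begin{equation}\label{e:n1}
\int f\cdot\varrho_t\circ\psi_t\dd\nu\longrightarrow\int_\Omega p.
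\end{equation}
For $f$ of integral zero and any smooth $\Phi$ with bounded derivatives, we get
\begin{equation}\label{e:n2}
\Big|\int f\cdot(\varrho_t\Phi)\circ\psi_t\dd\nu\Big|\leq Ct^{-1/2}\|f\|_k\|\Phi\|_{C^k(P)}.
\end{equation}

\emph{Suppose that $H\neq G$.} Transport along legs gives a continuous, flow-invariant, $G$-equivariant map $P_0\to H\backslash G$. So there is a real continuous invariant function on $P_0$ with mean $0$ and $L^2$ norm $1$ on every fiber. Approximate it uniformly by a smooth $\Phi$ with zero fiber means, and take $f=\varrho\Phi$. By \eqref{e:n1}, the left-hand side of \eqref{e:n2} is close to $1$ for large $t$. This is a contradiction.

\emph{Suppose that \textup{(D)} fails.} Map a Cayley graph of $\Gamma$ equivariantly into $M$, with edges made of legs. As a $1$-cycle, a loop in $M$ with $n$ legs is the sum of $O(n)$ loops with a bounded number of legs and of one loop of length $O(n)$ in this graph. Finitely generated nilpotent groups are finitely presented and have polynomial Dehn functions \cite{GHR}. So the last loop is a sum of $O(n^C)$ relator loops. Hence there is $k_0$ such that
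\begin{equation}\label{e:dehn}
|\chi(\hol\ell)-1|\leq Cn^C\eps_\chi
\end{equation}
for all loops $\ell$ in $M$ with $n$ legs. Here $\eps_\chi$ is the supremum of the left-hand side over loops in $M$ with at most $k_0$ legs.

Let $A$ and $T$ be large. As (D) fails, we can choose $\chi$ with $|\chi|\geq1$ so that, for $t=T|\chi|^A$, the bound \eqref{e:dehn} is as small as we like for $n=O(t)$. Consider the part of $\widehat P$ above a ball of radius $Ct$ in $M$. Join the projection of $\widehat w(x_*)$ to each point of this ball by $O(t)$ legs. If the lifted path ends at $\widehat w'$, set $\Phi_0(\widehat w'h)=\chi(h)$ for $h\in\R\times G$. Restrict $\Phi_0$ to $\{0\}\times P$, and let $R_h$ denote the action of $\R\times G$ on $P$. By \eqref{e:dehn}, up to arbitrarily small errors,
\[
\Phi_0\circ R_h=\chi(h)\Phi_0,\qquad|\Phi_0(w)-\Phi_0(w')|\leq C|\chi|\,d(w,w')^c,
\]
for flow times $O(t)$ within the ball, and for nearby $w,w'$. A partition of unity, at a scale which is a small multiple of $|\chi|^{-1/c}$, gives a smooth function $\Phi$ on $P$. It is uniformly close to $\Phi_0$ above the ball, and $\|\Phi\|_{C^k}\leq C|\chi|^C$.

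Since $|\chi|\geq1$, there is $h$ in a fixed compact set with $\chi(h)=-1$. The function
\[
f=\varrho\overline\Phi-(\varrho\overline\Phi)\circ R_h
\]
has integral zero. By \eqref{e:n1}, each of its two terms contributes approximately $\chi(t,1)$ to the integral in \eqref{e:n2}. So the left-hand side of \eqref{e:n2} is close to $2$. The right-hand side is at most $CT^{-1/2}|\chi|^{C-A/2}$, with $C$ independent of $A$ and $T$. For $A$ and $T$ large this is a contradiction, and Theorem~\ref{t3} is proved. \qed

\end{document}
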